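# Guarded Saturation: Context-Free Reachability in Nondeterministic Linear Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Context-free-language reachability is solved by saturating a table indexed by pairs of vertices, which takes quadratic space even on sparse graphs. We show that a nondeterministic machine can do without the table. It guesses entries as it needs them, and checks the guesses in registers that all levels of a recursion share. The resulting algorithm is unambiguous and uses $O(n\log n)$ bits on graphs with $n$ vertices. This is linear in the length of the input, so context-free reachability is a context-sensitive language. So is every Datalog query whose derived predicates are at most binary. For two-way nondeterministic pushdown automata we obtain nondeterministic space $O(n\log n)$, against the deterministic $O(n^2)$ bound of Aho, Hopcroft and Ullman from 1968. This last bound is one logarithmic factor short of showing that their languages are context-sensitive.

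## 1. Introduction

Fix a context-free grammar. The problem of *context-free-language (CFL) reachability* asks whether an edge-labelled graph has a path, between two given vertices, that spells a word of the grammar. It underlies recursive database queries [Yan90] and interprocedural program analysis [RHS95]. It also contains the recognition problem for two-way nondeterministic pushdown automata (2NPDA) [GHI67], where the graph consists of states paired with head positions.

The standard algorithm goes back to Aho, Hopcroft and Ullman [AHU68]. It takes cubic time and quadratic space. The time bound has been studied extensively as the "cubic bottleneck" [HM97]. Our concern is the space bound, and in particular whether the problem can be solved in nondeterministic linear space. By Kuroda's theorem [Kur64], this asks whether it is *context-sensitive*.

Guessing the path does not suffice, because the shortest suitable path can have length $2^{\Theta(n^2/\log n)}$ [Pie92]. Compressed certificates exist, but they have quadratically many entries [CMS22].

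### 1.1. Saturation and Recomputation

The standard algorithm derives facts of the form "some path from $u$ to $v$ spells a word generated by $A$", until no new fact appears. There are $O(n^2)$ possible facts, and the algorithm remembers all those it has derived.

To save space, one can forget facts and recompute them. Williams [Wil25], using the tree-evaluation algorithm of Cook and Mertz [CM24], showed that a multitape Turing machine running in time $t$ can be simulated in space $O(\sqrt{t\log t})$. Even a cubic-time Turing machine for CFL reachability would only give space about $n^{3/2}$ in this way.

Linear space calls for a bound governed by the number of facts, however long the search for each fact takes. The difficulty is that this search inspects the whole table, in an order that depends on what it finds.

### 1.2. Checking Guesses in a Shared Register

We cut the sequence of derived facts into about $n$ *windows* of about $n$ facts each. A fact from an earlier window is recomputed by a recursive call. The recursion has depth about $n$, so a suspended call can keep only $O(\log n)$ bits. It must forget its own window and guess it again later.

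The following procedure checks such guesses. Suppose that a vector $v\in\{-1,1\}^m$ is needed many times, and that $Z$ is an integer vector with arbitrary contents.

1. Compute $v$, record the number $\langle v,Z\rangle$, and forget $v$.
2. Whenever $v$ is needed, guess a vector $u\in\{-1,1\}^m$, add it to $Z$, and use it in place of $v$.
3. After $j$ guesses, compute $v$ again, and check that $\langle v,Z\rangle$ has increased by exactly $jm$.
4. Subtract $jv$ from $Z$.

We have $\langle v,u\rangle\le m$, with equality only for $u=v$. Wrong guesses therefore cannot cancel each other, and Step 3 detects them all at once. If the check succeeds, Step 4 restores $Z$. Hence a recursive call can use the same register while its caller is in the middle of Step 2. We call this procedure a *guard*.

### 1.3. Contributions

Our main technical result concerns any sequence of $T$ words of $w$ bits, each computable in space $O(w)$ with unrestricted access to the earlier ones. We show that the last word can be computed by an unambiguous nondeterministic machine in space $O(w\sqrt T)$ (Thm. 5.3). It has three consequences.

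- CFL reachability is in nondeterministic space $O(n\log n)$ and is context-sensitive (Thm. 5.5).
- Every Datalog query with at most binary derived predicates is context-sensitive (Cor. 5.6). This covers the control-flow analysis 0CFA and Andersen's points-to analysis.
- Every 2NPDA with $h$ input heads can be simulated in nondeterministic space $O(n^h\log n)$ (Cor. 5.7).

The first two conclusions leave no room for extra logarithmic factors. Nesting the above guard directly would cost $\Theta(\log^2 n)$ bits per suspended call. We bring this down to $O(\log n)$ by combining guards of different precision, based on an error-correcting code.

We do not settle whether 2NPDA languages are themselves context-sensitive. The graph of a 2NPDA has $\Theta(n)$ vertices but is specified by only $n$ input symbols, so a factor $\log n$ remains.

Sec. 2 expresses saturation as a recurrence. Sec. 3 introduces guards and a way of composing them, and Sec. 4 uses them to evaluate recurrences. Sec. 5 bounds the space cost and derives the consequences. Sec. 6 compares the result with storing the table, and Sec. 7 discusses related work.

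## 2. Saturation as a Recurrence

Machines are Turing machines with a read-only input $z$, where $|z|\ge2$. Space is measured in bits, and logarithms are binary. We write $(p,q]$ for the set of integers $\{p+1,\dots,q\}$.

A run of a nondeterministic machine may *abort*. We say that it *terminates* if it reaches its end without aborting. A machine computes a function *unambiguously* if, on every input, all runs are finite, exactly one terminates, and that run outputs the value of the function. Space bounds apply to all runs. If a predicate is computed unambiguously in space $S$, then both it and its negation are in $\mathsf{NSPACE}(S)$.

**Definition 2.1** (Recurrences). A *recurrence* consists of a deterministic machine $F$ and, for each input $z$, two integers $T\ge1$ and $w\ge\max(2,\log T,\log|z|)$ that are computable from $z$ in space $O(w)$. It defines *entries* $x_1,\dots,x_T\in\{0,1\}^w$ as follows. Given $z$ and $t$, the machine $F$ works in space $O(w)$, queries entries $x_s$ with $s<t$ as often as it likes, and halts with output $x_t$. Queries and answers are written on its work tape.

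Constants hidden in $O$-notation may depend on the recurrence, but not on $z$.

When its queries are answered correctly, $F$ never repeats a configuration. It therefore halts within $k_0$ steps, for some $k_0=2^{O(w)}$ that we fix. We will also run $F$ with wrong answers. We make it abort if it exceeds its time or space bound, queries an index outside $(0,t-1]$, or halts without producing a $w$-bit word.

**Definition 2.2** (Uniform Horn systems). A *uniform Horn system* assigns to each input $z$ a set of *atoms* $\{1,\dots,N\}$, a *goal* atom, and a set of *rules* $a_1,\dots,a_d\Rightarrow a$, subject to the following conditions.

- The number $d\ge0$ of premises is bounded by a constant, and $N\le|z|^{O(1)}$.
- The number $N$, the goal, and whether a given tuple is a rule can be computed in space $O(\log|z|)$.

An atom is *derivable* if it belongs to the least set closed under the rules.

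**Lemma 2.3** (Saturation). *For every uniform Horn system there is a recurrence with $T=N+1$ and $w=O(\log|z|)$ whose last entry is $1$ if the goal is derivable, and $0$ otherwise.*

*Proof.* For $t\le N$, let $x_t$ be the least atom that is not among $x_1,\dots,x_{t-1}$ and is the conclusion of a rule whose premises are all among them. Let $x_t=0$ if there is no such atom. This entry can be computed in space $O(\log|z|)$, by enumerating rules and scanning the earlier entries.

Every listed atom is derivable. If some $x_t$ is $0$, the listed atoms form a set closed under the rules. Otherwise all $N$ atoms are listed. In either case the list contains exactly the derivable atoms. The entry $x_{N+1}$ records whether the goal occurs in it. ∎

## 3. The Guarded Machine

Fix a recurrence and an input. Put
$$D=\lceil(\log T)/2\rceil,\qquad b=2^D .$$
Then $\sqrt T\le b<2\sqrt T$ and $D\le w$. We extend the recurrence with zero entries to length $b^2$, and cut it into $b$ *windows* of $b$ consecutive entries.

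The memory of the machine has four parts:

- a stack of *frames*, one for each active recursive call;
- a *buffer* $X[1],\dots,X[b]$ of $w$-bit words;
- a collection of *registers*, initially zero;
- a scratch area.

The last three parts are shared by all calls.

### 3.1. Encoding Strings as Vectors

Guards need an encoding under which any two distinct strings are at comparable distance. The *digit size* $\kappa$ trades the dimension of the vectors against the spread of the distances.

**Lemma 3.1** (Encoding). *Let $L\ge\kappa\ge1$ be integers, and put $m=\lceil4L/\kappa\rceil$ and $\Delta=\lceil L/(2\kappa)\rceil$. There is a map $e\colon\{0,1\}^L\to\{0,\dots,2^\kappa-1\}^m$, computable in space $O(L)$ uniformly in $L$ and $\kappa$, such that*
$$\Delta\le\|e(u)-e(v)\|^2\le 8\cdot4^\kappa\Delta\qquad\text{whenever }u\ne v .$$

*Proof.* We use the standard Gilbert–Varshamov argument. A $4L\times L$ Toeplitz matrix $G=(g_{i-j})$ over $\mathbb F_2$ is specified by $5L-1$ bits. Choose these bits uniformly at random.

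Let $y\neq0$ have its first non-zero coordinate at position $j$. Then $(Gy)_i$ is $g_{i-j}$ plus a sum of bits with smaller indices, so $Gy$ is uniformly distributed. By Hoeffding's inequality, its weight is at most $L/2$ with probability at most $\exp(-9L/8)<2^{-L}$. Hence some $G$ gives weight greater than $L/2$ to every $Gy$ with $y\ne0$. The first such $G$ can be found by exhaustive search in space $O(L)$.

Define $e(u)$ by padding $Gu$ with zeros and cutting it into $m$ digits of $\kappa$ bits. If $u\ne v$, then $e(u)$ and $e(v)$ differ in at least $\Delta$ digits, which gives the lower bound. The upper bound follows from $m\le8\Delta$. ∎

We lift the encoding to two vectors in $\mathbb Z^{m+2}$:
$$\varphi(u)=\bigl(e(u),\ \|e(u)\|^2,\ 1\bigr),\qquad\psi(v)=\bigl(-2e(v),\ 1,\ \|e(v)\|^2\bigr).$$
They satisfy
$$\langle\psi(v),\varphi(u)\rangle=\|e(u)-e(v)\|^2 .\tag{1}$$

### 3.2. Slots and Guards

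**Definition 3.2** (Slots and guards). A *slot* has three parameters: a *length* $\ell\ge1$, a *digit size* $\kappa\in\{1,\dots,w\}$, and a *capacity* $k\ge1$. It uses the encoding of Lem. 3.1 with $L=\ell w$, and it owns one register
$$Z\in(\mathbb Z/M\mathbb Z)^{m+2},\qquad\text{where } M=(8k\cdot4^\kappa+1)\Delta .$$
Taking residues in $\{0,\dots,M-1\}$, put
$$\mathit{seal}(v,Z)=\left\lfloor\frac{\langle\psi(v),Z\rangle\bmod M}{\Delta}\right\rfloor .$$
A *guard* on the slot has two local variables, $\sigma$ and $\mathit{count}$, and three operations.

- $\mathsf{open}(v)$ sets $\sigma:=\mathit{seal}(v,Z)$ and $\mathit{count}:=0$.
- $\mathsf{vote}(u)$ aborts if $\mathit{count}=k$. Otherwise it adds $\varphi(u)$ to $Z$ and increments $\mathit{count}$.
- $\mathsf{close}(v)$ aborts if $\mathit{seal}(v,Z)\ne\sigma$. Otherwise it subtracts $\mathit{count}\cdot\varphi(v)$ from $Z$.

Arguments shorter than $L$ bits are padded with zeros.

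**Lemma 3.3** (Unanimity). *Suppose that a guard performs*
$$\mathsf{open}(v),\ \mathsf{vote}(u_1),\ \dots,\ \mathsf{vote}(u_j),\ \mathsf{close}(v)$$
*with $j\le k$, and that $Z$ undergoes no net change between consecutive operations. Whatever the initial contents of $Z$, the last operation succeeds if and only if $u_1=\dots=u_j=v$. In that case it restores $Z$.*

*Proof.* If all votes equal $v$, then $\langle\psi(v),Z\rangle$ is unchanged by (1). The check succeeds, and the subtraction undoes the votes.

Otherwise put $E=\sum_i\|e(u_i)-e(v)\|^2$. Lem. 3.1 gives $\Delta\le E\le M-\Delta$. Let $r$ and $r'$ be the residues of $\langle\psi(v),Z\rangle$ at opening and at closing. By (1), the difference $r'-r$ is either $E$ or $E-M$. Hence $|r'-r|\ge\Delta$, and so $\lfloor r'/\Delta\rfloor\ne\lfloor r/\Delta\rfloor$. ∎

### 3.3. Routines and Guarded Composition

In Sec. 4 we define a recursive procedure $\mathit{Eval}(t)$ that computes $x_t$. The induction over windows will establish the following property.

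**Definition 3.4** (Reliability). The call $\mathit{Eval}(t)$ is *reliable* if, for all initial contents of the buffer and the registers, its runs are finite and exactly one of them terminates. That run must return $x_t$ and restore every register. It may overwrite the buffer.

For the rest of this section, fix a window $x_{o+1},\dots,x_{o+b}$, and assume that $\mathit{Eval}(t)$ is reliable for all $t\le o$. A value written to $X[s]$ is *true* if it equals $x_{o+s}$. For $J\subseteq(0,b]$, we write $X[J]$ for the concatenation of the cells with indices in $J$. To *guess* $X[J]$ is to overwrite these cells nondeterministically.

**Definition 3.5** (Routines). A *routine* is a program with a set of slots and a *target* $I\subseteq(0,b]$. It may read and write the buffer, make guesses, operate guards on its own slots, and call $\mathit{Eval}(t)$ for $t\le o$. Guesses and calls are its only sources of nondeterminism.

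It also has two instructions, $\mathsf{ask}(K)$ for $K\subseteq(0,b]$ and $\mathsf{emit}$, to which an *environment* responds.

- In response to $\mathsf{ask}(K)$, the environment must overwrite $X[K]$.
- In response to either instruction, it may overwrite any buffer cells, and change the registers of slots that do not belong to the routine.

All runs of a routine are finite. Each executes $\mathsf{emit}$ at most once, and exactly once if it terminates.

Informally, $\mathsf{ask}$ requests entries of the current window, and $\mathsf{emit}$ announces that the target entries are now in the buffer.

A run includes the responses of the environment, and it may be unfinished. We call it *well-served* if every value written by the environment is true. We call it *honest* if every guess of the routine is true and every call of $\mathit{Eval}$ follows its unique terminating run.

**Definition 3.6** (Correctness). A routine with target $I$ is *correct* if the following hold for all initial contents of the buffer and the registers.

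- **(C1)** A well-served honest run does not abort, and $X[I]$ is true when it executes $\mathsf{emit}$.
- **(C2)** A well-served run that terminates is honest, and restores the registers of the routine's slots.

We combine routines by a single operation. It runs a routine $P$ twice, and in between lets a routine $Q$ use guesses of the target of $P$.

**Definition 3.7** (Guarded composition). Let $P$ and $Q$ be routines with targets $J$ and $I$. Let $\rho$ be a slot of length at least $|J|$ that belongs to neither of them. The routine $P\triangleright_\rho Q$ has target $J\cup I$, and its slots are $\rho$ and those of $P$ and $Q$. It uses one guard on $\rho$, in three phases.

1. Run $P$, passing its asks on to the environment. Respond to its $\mathsf{emit}$ with $\mathsf{open}(X[J])$.
2. Run $Q$, responding as follows.
   - On $\mathsf{ask}(K)$: if $K$ meets $J$, guess $X[J]$ and perform $\mathsf{vote}(X[J])$. Then, if $K\setminus J$ is non-empty, execute $\mathsf{ask}(K\setminus J)$.
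   - On $\mathsf{emit}$: guess $X[J]$, perform $\mathsf{vote}(X[J])$, and execute $\mathsf{emit}$.
3. Run $P$ again, passing its asks on to the environment. Respond to its $\mathsf{emit}$ with $\mathsf{close}(X[J])$.

The routines $P$ and $Q$ may share slots. Since $\rho$ belongs to neither, the responses they receive are permitted by Def. 3.5.

**Lemma 3.8** (Composition). *Let $k$ be the capacity of $\rho$. Suppose that $P$ and $Q$ are correct, and that every run of $Q$ makes at most $k-1$ asks that meet $J$. Then $P\triangleright_\rho Q$ is correct.*

*Proof.* Let $v$ be the true value of $X[J]$. In any run there are at most $k$ votes. Moreover, the register of $\rho$ undergoes no net change between consecutive operations of the guard. Indeed, $P$, $Q$ and the environment do not operate on it directly, and any intervening call of $\mathit{Eval}$ has terminated and restored it. This holds whether or not the guesses are true.

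For (C1), consider a well-served honest run. The runs of $P$ and $Q$ within it are well-served and honest, so they do not abort. Every operation of the guard receives $v$, so by Lem. 3.3 the guard does not abort either. When $Q$ emits, $X[I]$ is true. The subsequent guess makes $X[J]$ true, so $X[J\cup I]$ is true when the composite emits.

For (C2), consider a well-served run that terminates. The operations $\mathsf{open}$ and $\mathsf{close}$ do not write to the buffer, so both runs of $P$ are well-served. They are honest by (C2) for $P$. Hence $\mathsf{open}$ and $\mathsf{close}$ both receive $v$, by (C1) for $P$. This argument does not depend on what happened in the second phase, because $P$ is correct for all initial contents of the buffer and the registers.

Since $\mathsf{close}$ succeeds, Lem. 3.3 shows that every vote equals $v$ and that the register of $\rho$ is restored. Every guess made in response to $Q$ is immediately voted, so all these guesses are true. The run of $Q$ is therefore well-served, and it is honest by (C2) for $Q$. Thus the whole run is honest. Finally, each phase restores the slots of the routine it runs, and makes no net change to the remaining slots of $P$ and $Q$. ∎

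One instance of composition serves to reduce the number of asks. Let $\mathit{Fetch}(J)$ be the routine "$\mathsf{ask}(J)$; $\mathsf{emit}$". It has no slots, and it is correct with target $J$. Define
$$\mathit{Cache}_\rho(J,Q)=\mathit{Fetch}(J)\triangleright_\rho Q ,$$
with its target reduced to that of $Q$. Reducing a target preserves correctness. For $J=\emptyset$, put $\mathit{Cache}_\rho(J,Q)=Q$.

A cache absorbs all asks of $Q$ that are contained in $J$, and makes at most two asks for $J$ instead. Asks disjoint from $J$ pass through unchanged.

## 4. Evaluation of Recurrences

We build a routine for a whole window by repeated halving. An interval is *dyadic* if it has the form $(a2^i,(a+1)2^i]$. Put
$$D_0=\min\bigl(D,\lceil2\log w\rceil\bigr),\qquad c=b/2^{D_0}.$$
The dyadic subintervals of $(0,b]$ of length $c$ are called *chunks*.

Inside a chunk the guarded strings are short. There we can afford one-bit digits, and we use a cache at every level to keep capacities constant. Above the chunks the strings are long, so we use larger digits, but there are few levels. The slots are as follows, and the same slots are used for every window.

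| slot | length $\ell$ | digit size $\kappa$ | capacity $k$ |
|---|---|---|---|
| $\mathrm{leaf}$ | $c$ | $w$ | $k_0+1$ |
| $\mathrm{join}_i$, for $1\le i\le D-D_0$ | $c$ | $1$ | $3$ |
| $\mathrm{cache}_i$, for $1\le i\le D-D_0$ | $c$ | $1$ | $7$ |
| $\mathrm{chunk}$ | $b$ | $w$ | $3^Dk_0+1$ |
| $\mathrm{top}_j$, for $1\le j\le D_0$ | $b/2^j$ | $\lceil w/j^2\rceil$ | $2\cdot3^{D_0}+1$ |

Until Thm. 4.3 we keep the window $x_{o+1},\dots,x_{o+b}$ fixed, and assume that $\mathit{Eval}(t)$ is reliable for $t\le o$.

For $q\in(0,b]$, the routine $\mathit{Step}(q)$ runs $F$ on the index $o+q$.

- It answers a query for $x_t$ with $t\le o$ by calling $\mathit{Eval}(t)$.
- It answers a query for $x_{o+s}$ with $1\le s<q$ by executing $\mathsf{ask}(\{s\})$ and then reading $X[s]$.
- When $F$ halts, it writes the output to $X[q]$ and executes $\mathsf{emit}$.

This routine has no slots and makes at most $k_0$ asks. It is correct with target $\{q\}$. Indeed, in a well-served honest run $F$ receives only correct answers, which gives (C1). The routine makes no guesses of its own, so every terminating run is honest, which gives (C2).

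Fix a chunk $(a,a+c]$. For each dyadic interval $(p,r]$ in it, of length $2^i$, we define a routine $A(p,r]$. In the second clause, $i\ge1$ and $q=(p+r)/2$.
$$
\begin{aligned}
A(p,p+1]&=\mathit{Cache}_{\mathrm{leaf}}\bigl((a,p],\ \mathit{Step}(p+1)\bigr),\\
A(p,r]&=\mathit{Cache}_{\mathrm{cache}_i}\bigl((a,p],\ A(p,q]\triangleright_{\mathrm{join}_i}A(q,r]\bigr).
\end{aligned}
$$
Each composition uses a slot that does not occur in its arguments, and each guarded interval has length at most $c$.

**Lemma 4.1** (Inside a chunk). *Let $r-p=2^i$. The routine $A(p,r]$ is correct with target $(p,r]$. Every run makes at most two asks for $(a,p]$, and none if $p=a$. It makes at most $3^ik_0$ other asks, all for singletons in $(0,a]$.*

*Proof.* By induction on $i$. For $i=0$, the routine $\mathit{Step}(p+1)$ makes at most $k_0$ asks, all for singletons in $(0,p]$. The capacity of $\mathrm{leaf}$ is therefore sufficient for Lem. 3.8, and the cache absorbs the singletons in $(a,p]$.

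Let $i\ge1$. The only asks of $A(q,r]$ that meet $(p,q]$ are its at most two asks for $(a,q]$. Capacity $3$ thus suffices, and $A(p,q]\triangleright_{\mathrm{join}_i}A(q,r]$ is correct with target $(p,r]$. Each of its three phases makes at most two asks for $(a,p]$, and none if $p=a$. Each also makes at most $3^{i-1}k_0$ asks for singletons in $(0,a]$.

At most six asks therefore meet $(a,p]$, so capacity $7$ suffices for the cache. The cache replaces these asks with at most two, and passes on the singletons. ∎

Next, for each dyadic interval $(p,r]\subseteq(0,b]$ of length at least $c$, we define a routine $B(p,r]$. In the second clause, $q=(p+r)/2$ and $q-p=b/2^j$ with $1\le j\le D_0$.
$$
\begin{aligned}
B(a,a+c]&=\mathit{Cache}_{\mathrm{chunk}}\bigl((0,a],\ A(a,a+c]\bigr),\\
B(p,r]&=B(p,q]\triangleright_{\mathrm{top}_j}B(q,r].
\end{aligned}
$$
Again each slot is long enough, and does not occur in the arguments of its composition.

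**Lemma 4.2** (Across chunks). *Let $r-p=2^ic$. The routine $B(p,r]$ is correct with target $(p,r]$. Every run makes at most $2\cdot3^i$ asks, all for $(0,p]$, and none if $p=0$.*

*Proof.* By induction on $i$. By Lem. 4.1, the routine $A(a,a+c]$ makes at most $3^Dk_0$ asks, all for singletons in $(0,a]$. Lem. 3.8 then gives the case $i=0$.

Let $i\ge1$. The routine $B(q,r]$ makes at most $2\cdot3^{i-1}\le2\cdot3^{D_0}$ asks, so Lem. 3.8 applies. Each of these asks is for $(0,q]$. It is passed on as an ask for $(0,p]$, or not at all if $p=0$. The two runs of $B(p,q]$ each contribute at most $2\cdot3^{i-1}$ further asks for $(0,p]$, and none if $p=0$. ∎

We can now define the procedure $\mathit{Eval}(t)$. Write $t=o+s$, where $o$ is a multiple of $b$ and $s\in(0,b]$. The procedure runs $B(0,b]$ for the window $x_{o+1},\dots,x_{o+b}$. It responds to $\mathsf{emit}$ by copying $X[s]$ into its frame, and returns this copy when the routine terminates.

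**Theorem 4.3** (Unique successful evaluation). *The call $\mathit{Eval}(t)$ is reliable for every $t\in(0,b^2]$.*

*Proof.* By induction on the window. Calls for earlier windows, if there are any, are reliable by the induction hypothesis. By Lem. 4.2, the routine $B(0,b]$ is then correct and makes no asks. The response to its $\mathsf{emit}$ does not write to the buffer, so every run is well-served.

All runs are finite, because the routine makes finitely many clocked runs of $F$ and the calls within them are finite. There is exactly one maximal honest run, because honesty determines every nondeterministic choice. By (C1), this run terminates and returns $x_t$. By (C2), no other run terminates, and this one restores the registers of the routine's slots. Any other register is touched only by calls for earlier windows, which restore it. ∎

## 5. Space-Cost Analysis

Registers are paid for once. Local variables are paid for once in each frame. We bound the two separately.

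**Lemma 5.1** (Cost of a guard). *Consider any slot of Sec. 4, with parameters $\ell,\kappa,k$. Its register takes $O(\ell w^2/\kappa)$ bits. The local variables of a guard on it take $O(\kappa+\log k)$ bits. Each operation needs $O(\ell w)$ bits of scratch space.*

*Proof.* For every slot, $\log\ell$, $\kappa$ and $\log k$ are $O(w)$, and hence $\log M=O(w)$. The register has $m+2=O(\ell w/\kappa)$ coordinates, which gives the first bound. The second follows from $\sigma\le8k\cdot4^\kappa$ and $\mathit{count}\le k$. An operation computes one encoding, in space $O(\ell w)$ by Lem. 3.1, and then does arithmetic on $O(w)$-bit numbers, one coordinate at a time. ∎

**Proposition 5.2** (Shared and local space). *The buffer, the registers and the scratch area take $O(bw)$ bits in total. Each frame takes $O(w)$ bits.*

*Proof.* The buffer takes $bw$ bits. By Lem. 5.1, the registers have the following sizes.

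- The registers of $\mathrm{leaf}$ and $\mathrm{chunk}$ take $O(bw)$ bits.
- The slots $\mathrm{join}_i$ and $\mathrm{cache}_i$ exist only if $D_0<D$, in which case $c\le b/w^2$. There are at most $2D\le2w$ of them, and each register takes $O(cw^2)=O(b)$ bits.
- The register of $\mathrm{top}_j$ takes $O(bw\,j^2/2^j)$ bits. These sizes sum to $O(bw)$.

A frame holds the index $t$, the result, and the configuration and clock of $F$. These take $O(w)$ bits. It also holds the current position within $B(0,b]$. At most $2D+2$ compositions are nested, and each is in one of three phases. The sequence of phases determines all the current intervals, so the position takes $O(D+1)=O(w)$ bits.

Finally, the frame holds the local variables of at most one guard for each slot. The guards on $\mathrm{leaf}$ and $\mathrm{chunk}$ take $O(w)$ bits. The at most $2D$ guards on $\mathrm{join}_i$ and $\mathrm{cache}_i$ take $O(1)$ bits each. Since $D_0=O(\log w)$, the guards on $\mathrm{top}_j$ take
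$$\sum_{j=1}^{D_0}O\!\left(\frac{w}{j^2}+D_0\right)=O(w+D_0^2)=O(w)$$
bits.

The response to an $\mathsf{ask}$ or an $\mathsf{emit}$ is carried out by moving outwards through the enclosing compositions of the current frame, performing guesses and guard operations. It never calls $\mathit{Eval}$. All responses can therefore use the same scratch area of $O(bw)$ bits. ∎

**Theorem 5.3** (Square-root evaluation). *The last entry $x_T$ of any recurrence can be computed unambiguously in space $O(w\sqrt T)$.*

*Proof.* Compute $T$ and $w$, allocate the shared memory, and call $\mathit{Eval}(T)$. This computes $x_T$ unambiguously by Thm. 4.3. Every recursive call concerns a strictly earlier window, so the stack holds at most $b$ frames on any run. By Prop. 5.2, the space is $O(bw)=O(w\sqrt T)$. ∎

Together with Lem. 2.3, this gives a bound that does not depend on the number of rules.

**Corollary 5.4.** *For every uniform Horn system, derivability of the goal can be decided unambiguously in space $O(\sqrt N\log|z|)$.*

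An instance of CFL reachability is written in the usual way: a source, a destination, and a list of labelled edges, with vertices named by strings over a fixed alphabet.

**Theorem 5.5** (Context-free reachability in linear space). *Fix a context-free grammar. CFL reachability on an instance $z$ with $n$ vertices can be decided unambiguously in space $O(n\log|z|)$, and this is $O(|z|)$. In particular, the positive instances form a context-sensitive language, and so do the negative instances.*

*Proof.* We may assume that all productions have the form $Y\to Y_1Y_2$, $Y\to\alpha$ or $Y\to\varepsilon$, where $\alpha$ is a terminal. In space $O(\log|z|)$ we can check that $z$ is well formed, and number the vertices in order of first occurrence.

Take an atom $[u,Y,v]$ for each non-terminal $Y$ and each pair of vertices. The rules are:

- $\Rightarrow[u,Y,u]$, for each production $Y\to\varepsilon$;
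- $\Rightarrow[u,Y,v]$, for each production $Y\to\alpha$ and each edge from $u$ to $v$ labelled $\alpha$;
- $[u,Y_1,u'],\ [u',Y_2,v]\Rightarrow[u,Y,v]$, for each production $Y\to Y_1Y_2$.

By induction on derivations in one direction and on parse trees in the other, $[u,Y,v]$ is derivable exactly when some path from $u$ to $v$ spells a word generated by $Y$. The goal is given by the source, the start symbol and the destination. This Horn system is uniform and has $N=O(n^2)$ atoms, so Cor. 5.4 gives space $O(n\log|z|)$.

If $n\le\sqrt{|z|}$, this is $O(|z|)$. Otherwise $\log|z|<2\log n$, and the bound is $O(n\log n)$. This is again $O(|z|)$, because $n$ distinct strings over a fixed alphabet have total length $\Omega(n\log n)$. The languages in nondeterministic linear space are exactly the context-sensitive ones [Kur64]. ∎

If names have $O(\log n)$ bits and no edge is listed twice, the bound is $O(n\log n)$ however dense the graph is.

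**Corollary 5.6** (Datalog). *Fix a Boolean Datalog query whose derived predicates have arity at most $r$. On a database $z$, given as a list of facts over $n\ge1$ named constants, it can be evaluated unambiguously in space $O(n^{r/2}\log|z|)$. For $r\le2$, the databases that satisfy it form a context-sensitive language.*

*Proof.* The atoms are the $O(n^r)$ ground instances of derived predicates. For the rules, take the ground instances of program rules whose database premises hold, and delete those premises. Whether a tuple is a rule can be decided in logarithmic space, by trying all assignments to the boundedly many variables. Cor. 5.4 gives the space bound. For $r\le2$ it is linear, as in the proof of Thm. 5.5. ∎

The analysis 0CFA derives one binary relation, "the abstraction $f$ may flow to the expression $e$". Andersen's analysis derives the binary relation "$p$ may point to $q$". Cor. 5.6 therefore applies to both, when a program is presented by the relations of its labelled syntax tree.

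**Corollary 5.7** (Two-way pushdown automata). *The language of a 2NPDA with $h$ input heads can be decided unambiguously in space $O(n^h\log n)$, where $n$ is the input length. In particular,*
$$\mathsf{2NPDA}\subseteq\mathsf{NSPACE}(n\log n).$$

*Proof.* We may assume acceptance by empty stack. A *surface configuration* consists of a state and $h$ head positions, and there are $O(n^h)$ of them. Take an atom $[u,\gamma,v]$ for each stack symbol $\gamma$ and each pair of surface configurations.

Suppose that a transition leads from $u$ to $u_0$ and replaces the top symbol $\gamma$ with $\gamma_1\cdots\gamma_d$, where $d\ge0$ and the leftmost symbol is on top. For all $u_1,\dots,u_d$, take the rule
$$[u_0,\gamma_1,u_1],\ \dots,\ [u_{d-1},\gamma_d,u_d]\ \Rightarrow\ [u,\gamma,u_d].$$
This is the usual triple construction. The atom $[u,\gamma,v]$ is derivable exactly when the automaton can go from $u$ with stack $\gamma$ to $v$ with empty stack. Add a goal that follows from every atom $[u,\gamma,v]$ in which $u$ and $\gamma$ are initial. The system is uniform and has $O(n^{2h})$ atoms, so Cor. 5.4 applies. ∎

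## 6. Guarding vs. Storing

The table compares three approaches to CFL reachability on $n$ vertices.

| approach | machine | space |
|---|---|---|
| storing all facts [AHU68] | deterministic | $O(n^2)$ |
| applying [Wil25], granted a cubic-time Turing machine | deterministic | $O(n^{3/2}\sqrt{\log n})$ |
| guarding (Thm. 5.5) | unambiguous | $O(n\log n)$ |

Storing the facts takes polynomial time. For our machine we claim only the time bound $2^{O(n\log n)}$ that follows from its space bound. Nondeterminism is also essential to the construction: after each recursive call, the forgotten part of a window is recovered by guessing.

Lowering the exponent in Cor. 5.4 would have a strong consequence for circuits. The classical depth reduction of Paterson and Valiant [PV76] turns size $s$ into depth $O(s/\log s)$, and we know of no general bound that saves a power of $s$. Below, circuits have fan-in at most two, and inputs count as gates.

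**Proposition 6.1.** *Let $0<\delta<1$. Suppose that, for every uniform Horn system, derivability of the goal is in nondeterministic space $O(N^{(1-\delta)/2}\log|z|)$. Then every Boolean circuit of size $s$ is equivalent to one of depth $O(s^{1-\delta}\log^2s)$.*

*Proof.* Let $z$ consist of a description of a circuit of size $s$, followed by an assignment to its inputs. Take the $2s$ atoms "gate $g$ has value $\beta$", with rules given by the assignment and by the truth tables of the gates. The goal is that the output gate has value $1$. By assumption, this can be decided in nondeterministic space $S=O(s^{(1-\delta)/2}\log s)$.

A nondeterministic machine using space $S\ge\log|z|$ can be simulated by circuits of depth $O(S^2)$ [Bor77]. Fixing the bits of $z$ that describe the original circuit gives the claim. ∎

This proposition concerns general Horn systems and polynomial savings. It is no obstacle to removing the remaining logarithm for 2NPDA.

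## 7. Related Work and Conclusion

Most work on the complexity of CFL reachability concerns time. Rytter [Ryt85] and Chaudhuri [Cha08] save a logarithmic factor in the cubic bound. Chistikov, Majumdar and Schepper [CMS22] give certificates for both positive and negative instances that can be checked in subcubic time. Theirs is the closest use of nondeterminism for this problem that we know, but the certificates have quadratic size. Balasubramanian and Majumdar [BM26] prove that pushdown reachability needs almost quadratic time on deterministic multitape Turing machines.

The idea of computing in a register that holds other data, and restoring it afterwards, is that of catalytic computation, due to Buhrman et al. [BCK+14]. Cook and Mertz [CM24] share such registers between the levels of a recursion. Williams [Wil25] balances their size against the depth of the recursion, by cutting a computation into blocks of about square-root length. Our overall organisation follows these works. Their algorithms are deterministic, rely on polynomial interpolation, and need space that grows with the number of blocks on which a block directly depends. In our setting a window may query all earlier windows adaptively.

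Nondeterministic catalytic machines were introduced by Buhrman et al. [BKLS18], and Koucký et al. [KMPS25] showed that nondeterminism adds no power to catalytic logarithmic space. That model requires the tape to be restored on every run. Our registers are restored only on the terminating run, so their result does not make our machine deterministic.

The other ingredients also have precedents. Computing a value, using it, and computing it again in order to erase it is the recursion of Bennett's reversible simulation [Ben89]. Checking many reads with one final checksum appears in the memory checkers of Blum et al. [BEG+94], which rely on secret randomness. Guards rely instead on strict convexity, as Behrend's construction of progression-free sets does [Beh46]. Replacing many tests with one test on a sum of non-negative quantities is also the principle of the controlling counter of Czerwiński and Orlikowski [CO21].

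In summary, a table of $T$ words, each computable in small space from the earlier ones, can be evaluated unambiguously in $O(\sqrt T)$ words. This places CFL reachability and binary Datalog in nondeterministic linear space. We leave two questions open: whether the same bound can be attained deterministically, and whether the last logarithmic factor can be removed for two-way nondeterministic pushdown automata.
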